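\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

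\begin{document}

\title{The sharp asymptotic codimension for ampleness of cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14M10. Secondary: 14F10, 32L10, 60B20}
\keywords{Complete intersections, ample cotangent bundle, holomorphic Morse inequalities}

\begin{abstract}
For $d\geq 2$, let $\gamma_d=(\sqrt d+\sqrt2)^2/(d-1)$. We show that the cotangent bundle of a general $n$-dimensional complete intersection of at least $(\gamma_d+\epsilon)n$ hypersurfaces of degrees at least $d$ in $\PP^N$ is ample, once $N$ is large in terms of $d$ and $\epsilon$. The constant $\gamma_d$ is optimal for every $d$. In particular, the number of quadrics needed is asymptotic to $8n$. We do not make the lower bound on $N$ explicit.
\end{abstract}

\maketitle

\section{Introduction}
Fix an integer $d\geq 2$ and a real number $\epsilon>0$. Let $X\subset\PP^N$ be a general complex complete intersection of dimension $n$, cut out by $c=N-n$ equations of degrees $d_i\geq d$. We prove that $\Omega_X$ is ample if $N\geq N_0(d,\epsilon)$ and
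$$c\geq(\gamma_d+\epsilon)\,n,\qquad\mbox{where}\quad\gamma_d=\frac{(\sqrt d+\sqrt2)^2}{d-1}.$$
Conversely, if all the $d_i$ equal $d$ and $\Omega_X$ is ample, then $c\geq\gamma_d(n-2\sqrt n)$. See Theorem \ref{thm-main}. The constants $\gamma_2=8$, $\gamma_3\approx4.95$, $\gamma_4\approx3.89,\dots$ decrease to $1$.

By a theorem of Schneider \cite{Schneider}, ampleness of $\Omega_X$ forces $c\geq n$. Debarre \cite{Debarre} conjectured that $c\geq n$ suffices when the degrees are large, and this was proved by Brotbek and Darondeau \cite{BD} and by Xie \cite{Xie}. The degree bounds of Xie and of Deng \cite{Deng} are super-exponential in $N$. Smaller bounds are known in higher codimension. Brotbek treated surfaces \cite{BrotbekCot}, and equal degrees $d\geq2N+3$ when $c\geq3n-2$ \cite{BrotbekExp}. The closest result to ours is due to Coskun and Riedl \cite{CR}, who proved ampleness for
$$c\geq2n-2,\qquad d_i\geq\frac{(2n-2)(24n-28)}{N-3n+3}+2.$$
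They also suggested that quadrics might suffice when $c\gg n$.

Our theorem confirms this and determines the asymptotic number of quadrics. For cubics, it lowers the codimension from about $48n^2$ to about $4.95n$. When $c=2n-2$ and $n$ is large, it lowers the degree from about $48n^2$ to the optimal value $15$. It also gives a degree bound independent of $n$ in every range $c\geq(1+\epsilon)n$. Unlike the bounds above, it says nothing for small $N$.

The proof has three steps. First, we produce symmetric differentials up to the sharp threshold by applying Demailly's Morse inequalities to random equations. Averaging Morse integrals goes back to Demailly \cite{DemaillyGGL}, and the curvature of complete intersections of large degree was studied by Mohsen \cite{Mohsen} and by Ancona and Gayet \cite{AG}. Here the dimension grows instead, and $\gamma_d$ comes from the edge of the spectrum of a random matrix. Second, we differentiate a symmetric differential with respect to the equations, in the spirit of Voisin \cite{Voisin} and Siu \cite{Siu}. This normally costs a twist by $\OO_X(1)$, which we cannot afford. We show that it costs nothing along a curve on which the relevant conormal vectors involve few variables. Third, we reduce to this situation by discarding a small fraction of the equations. This step is inspired by the technique of Riedl and Yang \cite{RY} used in \cite{CR}.

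\subsection*{Organization of the paper} In \S\ref{sec-big}, we prove the bigness statements. In \S\ref{sec-conormal}, we bound the slopes of conormal vectors along a curve. In \S\ref{sec-main}, we combine the two and show that the result is sharp.

\section{Bigness on varieties of configurations}\label{sec-big}
Let $W=\CC^{N+1}$, and let $P$ be the variety of flags $L\subset S\subset W$ of dimensions $1$ and $2$. Put $x=c_1(L^*)$ and $y=c_1((S/L)^*)$. Then $P=\PP\Omega_{\PP^N}$, and its tautological class is $y-x$. For $e\geq1$, define subbundles of $\Sym^eW$ by
$$E_{e,0}=0,\qquad E_{e,1}=L^e,\qquad E_{e,2}=L^{e-1}S.$$

\begin{definition}
A {\em type} is a pair $\tau=(e,r)$ with $d\leq e<2d$ and $r\in\{1,2\}$. A {\em system} is a tuple $F=(F_i)$, where each $F_i$ has a type $(e_i,r_i)$ and is a linear form on $\Sym^{e_i}W$. Let $Y_F\subset P$ be the locus where every $F_i$ vanishes on $E_{e_i,r_i}$.
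\end{definition}

If all $r_i=2$ and $F$ defines a smooth complete intersection $X$, then $Y_F=\PP\Omega_X$. Equations with $r_i=1$ will appear when we degenerate to reducible hypersurfaces. Let $c_\tau$ be the number of equations of type $\tau$, and let $\VV$ be the vector space of all systems with these numbers. We ignore types that do not occur, and we set
$$c=\tfrac12\sum_ir_i,\qquad n=N-c.$$

\begin{definition}
A {\em configuration} $\kappa$ of rank $u\geq1$ consists of a $u$-dimensional subspace $U\subset W$ and a subspace $K_\tau\subset\Sym^eU$ for each type $\tau=(e,r)$. We write $K_i$ for $K_{(e_i,r_i)}$. A system {\em annihilates} $\kappa$ if $F_i|_{K_i}=0$ for all $i$. Given constants $\eta,\delta>0$ and $u_0\geq2$, the numbers $c_\tau$ are {\em admissible} if $\eta N\leq c_\tau\leq2N$ and every configuration of rank $u\leq u_0$ satisfies
$$\Big|\sum_i\dim K_i-uN\Big|\geq\delta N.$$
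\end{definition}

In this section the $c_\tau$ are admissible and all ranks are at most $u_0$. Throughout the paper, constants depend only on fixed parameters such as $d,\eta,\delta,u_0$, and $N$ is large in terms of them.

The configurations with given dimensions form a smooth projective variety $\cG$ of dimension $uN+O(1)$. By admissibility and a dimension count, every configuration annihilated by a general system satisfies
\begin{equation}\label{eq-sparse}
\sum_i\dim K_i<N\dim U.
\end{equation}
For a subvariety $\cK\subset\cG$, let $\cI_\cK\subset\cK\times\VV$ be the vector bundle of pairs $(\kappa,F)$ such that $F$ annihilates $\kappa$, and let $\cK_F$ be its fiber over $F$. We call $\cK$ {\em dominant} if it is closed, irreducible and $\GL(W)$-invariant, and $\cI_\cK$ dominates $\VV$.

Give $\Sym^eW\subset W^{\otimes e}$ the standard Hermitian norm, and let linear maps act on it as derivations. A tangent vector $w$ to $\cG$ has a {\em horizontal} part $\xi:U\to U^\perp$ and a {\em vertical} part $\beta=(\beta_\tau)$, where $\beta_\tau:K_\tau\to K_\tau^\perp\cap\Sym^eU$. It moves $K_\tau$ by the map $\dot K_\tau:\phi\mapsto\xi\cdot\phi+\beta_\tau\phi$, whose two terms are orthogonal. The curvature forms of $\det U^*$ and $\det K_\tau^*$ are $|\xi|^2$ and $|\dot K_\tau|^2$, in Hilbert--Schmidt norms. We use the K\"ahler metric $|w|^2=|\xi|^2+\sum_\tau|\dot K_\tau|^2$, which is uniformly equivalent to $|\xi|^2+|\beta|^2$.

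For a Hermitian operator $T$ on $U$, let $T_\tau$ be the compression to $K_\tau$ of its action on $\Sym^eU$. Since $\xi$ takes values in $U^\perp$, we have
\begin{equation}\label{eq-xi}
|\xi\cdot\phi|^2=\langle\phi,(\xi^*\xi)_\tau\phi\rangle\qquad\mbox{for }\phi\in K_\tau.
\end{equation}
For a positive definite operator $\Sigma$ on $U$, put
$$H_\Sigma(w)=\tr(\xi\Sigma^{-1}\xi^*),\qquad Q_\Sigma(w)=\frac1N\sum_\tau c_\tau\tr(\dot K_\tau\Sigma_\tau^{-1}\dot K_\tau^*).$$

We will use the following two results.

\begin{theorem}[Demailly \cite{Demailly}]\label{thm-morse}
Let $\cL$ be a Hermitian line bundle with curvature $\theta$ on a compact complex manifold of dimension $m$. Suppose that the integral of $\theta^m$ over the set where $\theta$ has at most one negative eigenvalue is positive. Then $\cL$ is big.
\end{theorem}

\begin{theorem}[Bandeira, Boedihardjo and van Handel {\cite[\S2.1]{BBvH}}]\label{thm-free}
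Let $Z=Z_0+\sum g_\alpha Z_\alpha$, where $Z_0$ and the $Z_\alpha$ are Hermitian matrices of size $m\geq2$ and the $g_\alpha$ are independent standard real Gaussians. Let $Z_{\rm free}$ be obtained by replacing the $g_\alpha$ by a free semicircular family. Put $\sigma^2=\|\sum Z_\alpha^2\|$, and let $v^2$ be the norm of the covariance matrix of the entries of $Z$. For $t\geq0$, with probability at least $1-e^{-t^2}$, the spectrum of $Z$ lies within distance $O(\sqrt{v\sigma}(\log m)^{3/4}+vt)$ of that of $Z_{\rm free}$. The implied constant is absolute.
\end{theorem}

\begin{theorem}\label{thm-big}
Fix $\epsilon>0$ and $M\geq1$. The following holds for $N$ large. Let $\cK$ be dominant, and let $\cL$ be a Hermitian $\mathbb Q$-line bundle on $\cK$ whose curvature satisfies $|\theta(w)|\leq M|w|^2$. Suppose that at each smooth point of $\cK$ there is a $\Sigma$ with
$$M^{-1}\leq\Sigma\leq M\qquad\mbox{and}\qquad\theta\geq(1+\epsilon)H_\Sigma-Q_\Sigma.$$
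Then a positive multiple of $\cL$ has a nonzero section on $\cI_\cK$.
\end{theorem}

It will be essential that the bound on $N$ does not depend on $\cK$.

\begin{proof}
Give $\VV$ the standard complex Gaussian measure. Fix a smooth point $\kappa\in\cK$, condition $F$ to annihilate $\kappa$, and write $\EE_\kappa$ for the resulting expectation. We call an event {\em likely} if its probability is at least $1-e^{-aN}$ for a constant $a>0$. The tangent space to $\cK_F$ at $\kappa$ is the kernel of
$$J:T_\kappa\cK\to\bigoplus_iK_i^*,\qquad Jw=N^{-1/2}(F_i\circ\dot K_i)_i.$$
Both spaces have dimension $O(N)$. By invariance, $T_\kappa\cK$ is the sum of the whole horizontal space and a vertical space of bounded dimension. If $\xi$ and $\xi'$ have orthogonal images, then $\xi\cdot\phi\perp\xi'\cdot\phi$. Bessel's inequality therefore gives
\begin{equation}\label{eq-HS}
\|J\|_{HS}=O(N^{-1/2}|F|).
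\end{equation}

Suppose $\Sigma^{\pm1}$ are bounded and $\epsilon'>0$ is a constant. Temporarily give the source of $J$ the squared norm $H_\Sigma+\epsilon'|\beta|^2$, and give $K_\tau^*$ the norm dual to $\langle\phi,\Sigma_\tau\phi\rangle^{1/2}$. The sum of $\xi^*\xi$ over an orthonormal basis of the horizontal space is $(N+1-u)\Sigma$. By (\ref{eq-xi}), in these norms
\begin{equation}\label{eq-moments}
\EE_\kappa\|Jw\|^2=Q_\Sigma(w),\qquad\EE_\kappa JJ^*=1+O(1/N).
\end{equation}
Take $\Sigma$ as in the hypothesis. By Lemma \ref{lem-random} below, it is likely that $Q_\Sigma\leq(1+\epsilon')(H_\Sigma+\epsilon'|\beta|^2)$ on $\ker J$. Since $c_\tau\geq\eta N$, we have $|\beta|^2=O(Q_\Sigma)$. For small $\epsilon'$, it follows that $Q_\Sigma\leq(1+\epsilon/2)H_\Sigma$ and $|w|^2=O(H_\Sigma)$ on $\ker J$. Hence, for a constant $0<\theta_0\leq1$, it is likely that
\begin{equation}\label{eq-good1}
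\theta(w)\geq\theta_0|w|^2\qquad\mbox{for all }w\in\ker J.
\end{equation}

Let $m=O(N)$ be the dimension of the general $\cK_F$. Lemma \ref{lem-degenerate} lets us set aside a set of {\em degenerate} configurations such that an unconditioned $F$ annihilates one of them with probability at most $(\theta_0/M)^m/10$. If $\kappa$ is not degenerate, Lemma \ref{lem-scaling} gives another $\Sigma$, with $\Sigma^{\pm1}$ bounded, and a constant $\epsilon''>0$ such that $Q_\Sigma\leq(1-\epsilon'')H_\Sigma$ on horizontal vectors. Apply Lemma \ref{lem-random} to $(1-\epsilon'')^{-1/2}$ times the adjoint of the horizontal part of $J$, using (\ref{eq-moments}). Returning to the original norms, we find a constant $\theta_1>0$ such that it is likely that
\begin{equation}\label{eq-good2}
JJ^*\geq\theta_1.
\end{equation}
For nondegenerate $\kappa$, call $(\kappa,F)$ {\em good} if (\ref{eq-good1}) and (\ref{eq-good2}) hold, and {\em bad} otherwise.

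By the Kac--Rice (coarea) formula, for every measurable $h\geq0$,
\begin{equation}\label{eq-KR}
\EE\int_{\cK_F}h\,d{\rm vol}=a_0\int_\cK\EE_\kappa\big[h\det(JJ^*)\big]\,d{\rm vol}(\kappa),
\end{equation}
where $a_0>0$ is independent of $h$. We take $h=|\det(\theta|_{\ker J})|$, so that
$$h\det(JJ^*)=|\det Z|,\qquad Z=\begin{pmatrix}\theta&J^*\\J&0\end{pmatrix}.$$
At a good pair, all the eigenvalues $z_j$ of $Z$ satisfy $|z_j|\geq\theta_2$, for a constant $\theta_2>0$. Put $\Psi=\sum_j\log\max(|z_j|,\theta_2)$. Then $|\det Z|\leq e^\Psi$, with equality at good pairs. By (\ref{eq-HS}) and the Hoffman--Wielandt inequality, $\Psi$ is an $O(1)$-Lipschitz function of $F$. Gaussian concentration shows that $\EE_\kappa e^{2\Psi}=O(e^{2\EE_\kappa\Psi})$, and that $\Psi\geq\EE_\kappa\Psi-O(1)$ with probability at least $1/2$. Since good pairs are likely, the Cauchy--Schwarz inequality gives
$$\EE_\kappa\big[|\det Z|\,1_{\rm bad}\big]\leq\tfrac12\,\EE_\kappa\big[|\det Z|\,1_{\rm good}\big].$$
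The same argument applies with $\theta$ replaced by the metric, that is, with $h=1$.

The volume $V$ of the general $\cK_F$ does not depend on $F$. The degenerate part has expected volume at most $V/10$. By (\ref{eq-KR}), the good part therefore has expected volume at least $3V/5$, and
$$\EE\Big[\int_{\rm good}h-\int_{\rm bad}h-\int_{\rm degenerate}h\Big]\geq\frac3{10}\theta_0^mV-\frac1{10}\theta_0^mV>0.$$
The quantity in brackets is thus positive for a set of $F$ of positive measure, hence for some very general $F$. Applying Theorem \ref{thm-morse} to a resolution, we see that $\cL$ is big on a component of $\cK_F$. So some multiple of $\cL$ has a nonzero section on $\cK_F$, and its direct image on the affine space $\VV$ has positive rank. This proves the theorem, given the three lemmas below.
\end{proof}

\begin{lemma}\label{lem-random}
Fix $\epsilon>0$. Let $J=\sum g_\alpha J_\alpha$ be a matrix of size $O(N)\times O(N)$, where the $g_\alpha$ are independent standard complex Gaussians. Suppose that $\|J\|_{HS}=O(N^{-1/2}|g|)$, that $\EE JJ^*\leq1$ and that $\Gamma=\EE J^*J$ is bounded. Then it is likely that
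$$(1+\epsilon^{-1})J^*J\geq\Gamma-1-2\epsilon.$$
\end{lemma}
\begin{proof}
In the free model, $g_\alpha$ becomes a circular element. It can be realized on the full Fock space as $l_\alpha+r_\alpha^*$, where the $l_\alpha$ and $r_\alpha$ are isometries with mutually orthogonal ranges. Thus $J_{\rm free}=A+B$ with $A^*A=\Gamma$ and $BB^*\leq1$. The inequality $|a|^2\leq(1+\epsilon^{-1})|a+b|^2+(1+\epsilon)|b|^2$ gives $(1+\epsilon^{-1})J_{\rm free}^*J_{\rm free}\geq\Gamma-1-\epsilon$. Put $J'=(1+\epsilon^{-1})^{1/2}J$ and
$$Z(z)=\begin{pmatrix}z+1+\epsilon-\Gamma&J'^*\\J'&-1\end{pmatrix},\qquad\epsilon\leq z\leq\epsilon+\|\Gamma\|.$$
Taking Schur complements shows that $Z(z)_{\rm free}$ has a uniformly bounded inverse. Apply Theorem \ref{thm-free} on a fine finite net of values of $z$, with $v=O(N^{-1/2})$ and $t$ a small multiple of $\sqrt N$. It is then likely that all the $Z(z)$ are invertible. In that case $J'^*J'+1+\epsilon-\Gamma$ has no eigenvalue below $-\epsilon$.
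\end{proof}

For $\sigma>0$, call $\kappa$ {\em $\sigma$-degenerate} if there is a configuration $(U',K'_\tau)$ violating (\ref{eq-sparse}) such that $U'\subset U$ and every unit vector of $K'_\tau$ has distance less than $\sigma$ from $K_\tau$.

\begin{lemma}\label{lem-degenerate}
For every $b>0$, there is a constant $\sigma>0$ such that a Gaussian system annihilates some $\sigma$-degenerate configuration with probability at most $b^N$.
\end{lemma}
\begin{proof}
Consider the event that $\sum_{i\text{ of type }\tau}|F_i(w_1\cdots w_e)|^2\leq R^2N$ for all $\tau=(e,r)$ and all unit vectors $w_j\in W$. A union bound over a net of small constant mesh shows that it fails with probability at most $e^{O(N)-R^2N/8}$. Fix $R$ so that this is at most $b^N/2$. On this event, $F$ has norm $O(\sqrt N)$ on the symmetric powers of every subspace of dimension at most $2u_0$.

There are boundedly many possible dimensions for a configuration $(U',K'_\tau)$ violating (\ref{eq-sparse}). Fix them. Such configurations, together with orthonormal bases, have a $\sigma$-net with $O(1/\sigma)^{2u'N+O(1)}$ points, where $u'=\dim U'$. At a net point, the values of the $F_i$ on the bases of the $K'_i$ are independent standard complex Gaussians, and there are at least $(u'+\delta)N$ of them. If the event above holds and $F$ annihilates a $\sigma$-degenerate configuration, then at some net point this vector of values has norm $O(\sigma\sqrt N)$. For a given point, this has probability $O(\sigma)^{2(u'+\delta)N}$. The union bound is $e^{O(N)}\sigma^{2\delta N-O(1)}$, which is at most $b^N/2$ for small $\sigma$.
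\end{proof}

The last lemma is a form of operator scaling; compare \cite{Gurvits}.

\begin{lemma}\label{lem-scaling}
For every $\sigma>0$, there is a constant $\epsilon>0$ with the following property. If $\kappa$ is not $\sigma$-degenerate, then there is a $\Sigma$ with $\epsilon\leq\Sigma\leq\epsilon^{-1}$ such that $Q_\Sigma\leq(1-\epsilon)H_\Sigma$ on horizontal vectors.
\end{lemma}
\begin{proof}
Put $\alpha_\tau=c_\tau/N$ and
$$\Phi(\Sigma)=\tr\Sigma+\sum_\tau\alpha_\tau\log\det\Sigma_\tau-\log\det\Sigma.$$
We first show that $\Phi$ has a minimum. Take a sequence of positive definite $\Sigma$ leaving every compact set, with eigenvalues $\rho_1\leq\dots\leq\rho_u$. We may assume that the eigenflags converge to $U_1\subset\dots\subset U_u$. Let $a_{\tau,l}=\dim(K_\tau\cap\Sym^eU_l)$ and $a_{\tau,0}=0$. By nondegeneracy, $\delta_l=l-\sum\alpha_\tau a_{\tau,l}>0$ for $l\geq1$. If $T$ is the projection onto $U_{l-1}^\perp$, then $\ker T_\tau$ has dimension $a_{\tau,l-1}$. Along the sequence, all but $a_{\tau,l-1}$ eigenvalues of $\Sigma_\tau$ therefore exceed a fixed positive multiple of $\rho_l$. Hence
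$$\Phi(\Sigma)\geq\rho_u-\delta_u\log\rho_u+\sum_{l<u}\delta_l\log(\rho_{l+1}/\rho_l)-{\rm const},$$
which tends to infinity.

At a minimum, $\sum\alpha_\tau\tr(\Sigma_\tau^{-1}T_\tau)=\tr(\Sigma^{-1}T)-\tr T$ for all Hermitian $T$. In particular,
$$\sum_\tau\alpha_\tau\tr(\Sigma_\tau^{-1}T_\tau)<\tr(\Sigma^{-1}T)\qquad\mbox{for all nonzero }T\geq0.$$
For fixed $\Sigma$, this condition is open in $(\alpha_\tau,K_\tau)$. After identifying $U$ isometrically with $\CC^u$, the admissible and nondegenerate data $(\alpha_\tau,K_\tau)$, with $\alpha_\tau$ real, form a compact set independent of $N$. So finitely many $\Sigma$ suffice, with a uniform margin. Now take $T=\xi^*\xi$ and use (\ref{eq-xi}).
\end{proof}

We need two cases of Theorem \ref{thm-big}.

\begin{corollary}\label{cor-big}
Fix a rational $\epsilon>0$, and let $N$ be large.
\begin{enumerate}
\item For every dominant $\cK$, a positive multiple of $(1+\epsilon)Nc_1(U^*)-\sum_ic_1(K_i^*)/e_i$ has a nonzero section on $\cI_\cK$.
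\item Let $s>1$ be a rational number sufficiently close to $1$ in terms of $d$ and $\epsilon$. If $c-\gamma_dn\geq\epsilon N$ and the general $Y_F$ is nonempty, then a positive multiple of $y-sx$ has a nonzero section on $\{(p,F):p\in Y_F\}$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), take $\Sigma=1$. Then $\Sigma_\tau=e$, and the class has curvature $N((1+\epsilon)H_\Sigma-Q_\Sigma)$.

For (2), embed $P$ in $\cG$ by $U=S$ and $K_\tau=E_\tau$. Let $v_0,v_1$ be an orthonormal basis of $S$ with $v_0\in L$. Take $\Sigma={\rm diag}(1,\rho)$, where $\rho=1+\sqrt{2d}$. For a tangent vector to $P$, put $a=|\xi v_0|^2$ and $b=|\xi v_1|^2$, and let $z$ be the squared norm of its component in $\Hom(L,S/L)$. The curvature of $y-sx$ is $b-sa-(1+s)z$.

The vectors $v_0^e$ and $\sqrt e\,v_0^{e-1}v_1$ are orthonormal eigenvectors of $\Sigma$, with eigenvalues $e$ and $e-1+\rho$. An equation of type $(e,1)$ or $(e,2)$ therefore contributes
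$$a+z\qquad\mbox{or}\qquad a+\frac{(e-1)(a+2z)+b}{e-1+\rho},$$
respectively, to $NQ_\Sigma$. Put
$$h=\sum_{r_i=1}\frac12+\sum_{r_i=2}\frac{e_i-1}{e_i-1+\rho}\ \geq\ \frac{c(d-1)}{d-1+\rho}=\frac c{\gamma_d}\cdot\frac{\rho+1}{\rho-1}.$$
For $\epsilon'>0$ and $n'=n+\epsilon'N$, we obtain
$$N\big((1+\epsilon')H_\Sigma-Q_\Sigma\big)=\frac{h+n'}\rho\,b-(h-n')a-2hz.$$
Now $\rho(h-n)-(h+n)\geq(\rho+1)\epsilon N/\gamma_d$. If $\epsilon'$ and $s-1$ are small, there is thus a bounded rational $\nu>0$ with $(h+n')/\rho\leq\nu N\leq(h-n')/s$. Theorem \ref{thm-big} applies to $\nu(y-sx)$.
\end{proof}

\section{Conormal vectors along a curve}\label{sec-conormal}
Let $B$ be a vector bundle on a smooth projective curve $C$. Write $B^{>\mu}$ for the part of its Harder--Narasimhan filtration with slopes greater than $\mu$. The largest degree of a subsheaf of $B$, possibly zero, is
$$\deg_+B=\deg B^{>0}=\int_0^\infty\rk B^{>\mu}\,d\mu.$$
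It is subadditive in exact sequences, scales by the degree under finite covers, and satisfies $\deg_+B^*=\deg B^*+\deg_+B$. We call $B$ {\em nonpositive} if $\deg_+B=0$. This means that $B^*$ is nef, so it passes to symmetric powers \cite[\S6.4]{Lazarsfeld}.

If $B$ is semistable of slope $\mu>0$, then on a finite cover it has a line subbundle of positive degree. Moreover, this subbundle can be chosen to avoid given hyperplanes in finitely many fibers. Indeed, let $\zeta$ be the tautological class on the bundle of lines in $B$, and let $f$ be the class of a fiber. For small rational $\epsilon>0$, the class $\zeta+(\mu+\epsilon)f$ is ample. A general complete intersection curve of its multiples has negative $\zeta$-degree and misses any given set of codimension $2$.

Now let $C\to P$ be a morphism, and write $x$ and $y$ also for the degrees of these classes on $C$. Assume $x,y>0$. Let $U$ be a subbundle of $W\otimes\OO_C$ containing $S$. Put
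$$B_{e,r}=\Sym^eU/E_{e,r},\qquad q_r=\deg_+B_{1,r},\qquad m_1=x,\qquad m_2=\min(x,y).$$
Throughout this section we assume that, for some $\lambda<\min(1,d/3)$,
\begin{equation}\label{eq-q}
2q_1\leq\lambda m_1\qquad\mbox{and}\qquad q_2\leq\lambda m_2.
\end{equation}
These assumptions are preserved by finite covers.

Let $\Delta:\Sym^eU\to U\otimes\Sym^{e-1}U$ be the map $w_1\cdots w_e\mapsto\sum_jw_j\otimes\prod_{l\neq j}w_l$. For a system $F$, contracting the second factor with $F_i$ and summing over $i$ gives
$$\Theta:\bigoplus_i\Sym^{e_i}U\to U\otimes W^*.$$
Thus $\langle\Theta(\phi),\xi\rangle=\sum_iF_i(\xi\cdot\phi_i)$ for $\xi\in{\rm End}(W)$.

\begin{theorem}\label{thm-conormal}
Suppose that the differentials $dF_i$ are linearly independent at every point of the image of $C$ in $\PP^N$. Then the kernel $\cN$ of the map
$$\bigoplus_iB_{e_i,r_i}\to(U/S)\otimes W^*$$
induced by $\Theta$ is nonpositive.
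\end{theorem}

The idea is to lift a positive line bundle from $\cN$ to the trivial bundle, where it cannot exist. For $r=1,2$, consider
\begin{equation}\label{eq-ext}
0\to G_{e,r}\to B_{e,r-1}\to B_{e,r}\to0,\qquad G_{e,1}=L^e,\quad G_{e,2}=L^{e-1}\otimes S/L.
\end{equation}
Note that $\deg G_{e,r}\leq-(e-1)x-m_r$. Let $A$ be a line bundle of positive degree. A {\em lift} of $\phi:A\to B_{e,r}$ is a rational map $A\dashrightarrow B_{e,r-1}$ inducing $\phi$. Let $p(\phi)$ be the least degree of the polar divisor of a lift.

\begin{lemma}\label{lem-rank}
If $e\geq2$ and $\phi:A\to B_{e,r}$, then $r\min(p(\phi),m_r)\leq q_r+\deg_+B_{e-1,r}$.
\end{lemma}
\begin{proof}
Write $E=E_{1,r}$, $E'=E_{e-1,r}$ and $U'=\Sym^{e-1}U$. The coboundary of $\phi$ lies in $H^1(A^{-1}\otimes E_{e,r})$ and dies in $H^1(A^{-1}\otimes\Sym^eU)$. Its image under $\Delta$ defines an extension
$$0\to A^{-1}\otimes E\to\cE\to E'^*\to0.$$
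Let $\cE'$ be its pullback along $U'^*\to E'^*$, and let $\cE''$ be the pushout of $\cE'$ along $E\to U$. The extension $\cE''$ splits, so it contains $U'^*$. Also $\cE''/\cE'=A^{-1}\otimes U/E$, and the kernel of $\cE'\to\cE$ is $(U'/E')^*$. Hence $\deg U'^*\leq\deg_+\cE+q_r+\deg_+(U'/E')^*$, or equivalently
\begin{equation}\label{eq-rank}
\deg E'^*-\deg_+\cE\leq q_r+\deg_+B_{e-1,r}.
\end{equation}

We claim that $\cE$ has a filtration whose $r$ graded pieces are extensions $0\to M_1\to\cE_j\to M_2\to0$ of line bundles. Here $\deg M_1\leq-m_r$ and $\deg M_2\geq m_r$, and each extension class is a nonzero multiple of the coboundary of $\phi$ in (\ref{eq-ext}). This is clear for $r=1$. For $r=2$, we use
$$\Delta(v_0^e)=e\,v_0\otimes v_0^{e-1},\qquad\Delta(v_0^{e-1}v_1)=v_1\otimes v_0^{e-1}+(e-1)\,v_0\otimes v_0^{e-2}v_1.$$
There is no term $v_1\otimes v_0^{e-2}v_1$. So $\cE$ contains an extension of $G_{e-1,2}^*$ by $A^{-1}\otimes L$, and the quotient is an extension of $G_{e-1,1}^*$ by $A^{-1}\otimes S/L$. The two multiples are $e-1$ and $1$. This proves the claim.

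A subsheaf of $\cE_j$ that has rank $2$ or lies in $M_1$ has degree at most $\deg M_2-m_r$. Any other subsheaf maps isomorphically onto some $M_2(-D)$, and then $\deg D\geq p(\phi)$. Thus $\deg M_2-\deg_+\cE_j\geq\min(p(\phi),m_r)$. Sum over $j$ and use (\ref{eq-rank}).
\end{proof}

\begin{lemma}\label{lem-lift}
For each $A$ and $r$, there is an effective divisor $D$ of degree less than $m_r$ such that every $\phi:A\to B_{e,r}$ with $e\geq d$ lifts to a map $A(-D)\to B_{e,r-1}$.
\end{lemma}
\begin{proof}
We first prove that $\deg_+B_{e,r}\leq q_r$ by induction on $e$, adapting Castelnuovo's hyperplane section argument. Let $e\geq2$ and assume the bound for $e-1$. By Lemma \ref{lem-rank} and (\ref{eq-q}),
\begin{equation}\label{eq-poles}
p(\phi)\leq\lambda m_r\qquad\mbox{for all }\phi:A\to B_{e,r}.
\end{equation}
This holds for every $A$ of positive degree, on $C$ and on its finite covers.

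Let $\ell\in W^*$ be general, and let $\Gamma\subset C$ be the reduced divisor of degree $x$ where $\ell$ vanishes on $L$. Let $R_r$ be the kernel of the contraction $\partial_\ell:B_{e,r}\to B_{e-1,r}$. It suffices to show that $R_r$ is nonpositive. This holds for $R_0$, which lies in a trivial bundle. The map $\partial_\ell:G_{e,r}\to G_{e-1,r}$ vanishes exactly on $\Gamma$, so the snake lemma gives an exact sequence
$$0\to R_{r-1}\to R_r\to\OO_\Gamma.$$
Suppose that $R_{r-1}$ is nonpositive, but that the maximal destabilizing subbundle $R$ of $R_r$ has positive slope. Then $R\to\OO_\Gamma$ is nonzero. The bundles $R$ form a family over an open subset of $W^*$, and the variety of pairs $(\ell,t)$ with $t\in\Gamma$ is irreducible. Therefore $R\to\OO_\Gamma$ is nonzero at every point of $\Gamma$.

After passing to a finite cover and pulling back $\Gamma$, we find a line subbundle $A'\subset R$ of positive degree that surjects onto $\OO_\Gamma$. The inclusion $A'\to B_{e,r}$ has a lift through $R_{r-1}$ whose polar divisor is exactly $\Gamma$. By (\ref{eq-poles}), it also has a lift with polar divisor $D'$ of degree less than $m_r\leq x$. Their difference is a nonzero section of $A'^{-1}\otimes G_{e,r}(\Gamma+D')$, which has negative degree. This contradiction completes the induction, so (\ref{eq-poles}) holds for all $e\geq2$.

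Now take $e=d$. We have $3\lambda m_r<dm_r\leq-\deg G_{d,r}$. So a rational section of $A^{-1}\otimes G_{d,r}$ with at most $3\lambda m_r$ poles is zero. It follows that the lift of $\phi$ with at most $\lambda m_r$ poles is unique and depends linearly on $\phi\in\Hom(A,B_{d,r})$. Let $D$ be its polar divisor for general $\phi$. Then $D$ bounds the poles for every $\phi$.

Finally, let $e>d$, and let $\tilde\phi$ be a lift of $\phi$ with at most $\lambda m_r$ poles. For general $\ell$, the contraction $\partial_\ell^{e-d}\tilde\phi$ is a lift of $\partial_\ell^{e-d}\phi$ with the same polar divisor. By uniqueness, this divisor is at most $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-conormal}]
For $r=0,1,2$, let $\cN_r$ be the kernel of the induced map
$$\Theta_r:\bigoplus_iB_{e_i,\min(r,r_i)}\to B_{1,r}\otimes W^*.$$
Thus $\cN_2=\cN$, and $\cN_0$ lies in a trivial bundle. Suppose that $\cN_{r-1}$ is nonpositive and $\cN_r$ is not. After a finite cover, there is a nonzero map $\phi:A\to\cN_r$ with $\deg A>0$. Use Lemma \ref{lem-lift} to lift its components with $r_i\geq r$, and call the result $\tilde\phi$. Then $\Theta_{r-1}\tilde\phi$ maps $A(-D)$ to $G_{1,r}\otimes W^*$. Since $\deg A(-D)>-m_r\geq\deg G_{1,r}$, this map is zero.

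Locally, $\tilde\phi$ is the sum of a regular lift and a rational section $\chi$ of $\bigoplus_{r_i\geq r}G_{e_i,r}$. Hence $\Theta_{r-1}\chi$ is regular. On this sum, $\Theta_{r-1}$ is given by the differentials $dF_i$, up to nonzero scalars, so it is injective on every fiber. Therefore $\chi$ is regular. Thus $\tilde\phi$ is a nonzero regular map $A\to\cN_{r-1}$, a contradiction.
\end{proof}

\section{Ampleness and its threshold}\label{sec-main}
In this section we use the language of generic points over $k=\overline{\mathbb Q}$. The {\em locus} of a complex point over a countable field is the smallest closed set defined over that field and containing the point. The point is {\em generic} in its locus. When no field is named, we mean $k$.

We first show that, after a few equations are discarded, passing through a point of a given curve imposes only boundedly many linear conditions on each remaining equation.

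\begin{proposition}\label{prop-linear}
For every $\eta>0$, there are constants $u_0$ and $\delta$ such that the following holds for $N$ large. Let $F^0$ be a generic system with $3\eta N\leq c^0_\tau\leq2N$ equations of type $\tau$. Let $f:C\to Y_{F^0}$ be a morphism from a smooth projective curve. After translating $f$ and replacing $C$ by a finite cover, there exist
\begin{itemize}
\item a generic system $F$ with admissible numbers $c_\tau=c_\tau^0-j$, where $0\leq j\leq2\eta N$;
\item a family $\kappa=(U,K_\tau)$ of configurations on $C$ annihilated by $F$, with $S\subset U$, $E_\tau\subset K_\tau$ and $\rk U\leq u_0$;
\item a countable algebraically closed field $k'$ over which $f$ and $\kappa$ are defined, and a point $t\in C$ generic over $k'(F)$,
\end{itemize}
with the following property. If $\kappa'$ is a family of subconfigurations of $\kappa$ defined over $k'$, then $F$ is generic over $k(f(t),\kappa(t),\kappa'(t))$ among the systems annihilating $\kappa(t)$.
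\end{proposition}
\begin{proof}
Translate $f$ by an element of $\GL(W)$ that is generic over a field of definition of $f$ and $F^0$. Let $k'$ be a countable algebraically closed field of definition of the new $f$. Let $t$ be generic over $k'$, and put $p=f(t)$. Let $I_\tau(C)$ be the space of forms vanishing on $E_\tau$ along $C$. Choose infinitely many elements of each $I_\tau(C)$, independent and generic over $k'(t)$.

For a finite set $\Lambda$ of these elements, let $|\Lambda|$ be the vector that counts its members of each type. Let $I_\tau(\Lambda)$ be the locus over $\overline{k(p,\Lambda)}$ of a further element of type $\tau$. It is the smallest closed set defined over this field that contains $I_\tau(C)$. By symmetry, its codimension $a_\tau$ depends only on $|\Lambda|$, and it is nondecreasing in $|\Lambda|$.

A set with $|\Lambda|=(c^0_\tau)$ is a generic system, because it specializes to the translate of $F^0$. Adjoining $p$ to the base field lowers its transcendence degree by at most $\dim P<2N$. Hence $ja_\tau\leq2N$ when $|\Lambda|=(c_\tau^0-j)$. For $\eta N\leq j\leq2\eta N$, the $a_\tau$ are thus monotone in $j$ and at most $2/\eta$. They are therefore all constant on a subinterval whose length is a fixed positive multiple of $N$. Choose $j$ in its upper half and put $c_\tau=c_\tau^0-j$. There is an integer $b$, at least a fixed positive multiple of $N$, such that the $a_\tau$ are constant for $(c_\tau)\leq|\Lambda|\leq(c_\tau+b+1)$.

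Suppose $(c_\tau)\leq|\Lambda|\leq(c_\tau+b)$, and let $G,G'$ be two further elements of type $\tau$. Since $a_\tau$ is constant, $(G,G')$ is generic in $I_\tau(\Lambda)^2$ over $\overline{k(p,\Lambda)}$. But $G-G'\in I_\tau(C)\subset I_\tau(\Lambda)$. So $I_\tau(\Lambda)$ is a closed subgroup, that is, a linear subspace. Adding an element to $\Lambda$ can only shrink it, so it is the same subspace $I_\tau$ for all $\Lambda$ in this range. Taking two disjoint sets $\Lambda$ shows that $I_\tau$ is defined over $\overline{k'(t)}$. After a finite cover, $I_\tau^\perp$ is the fiber at $t$ of a subbundle $K_\tau\subset\Sym^eW\otimes\OO_C$. It contains $E_\tau$, since the fiber of $E_\tau$ at $t$ is defined over $k(p)$.

Let $F$ be a set with $|F|=(c_\tau)$, and extend it to a set $\Lambda$ with $|\Lambda|=(c_\tau+b)$. Write $I=(I_\tau)$. Each member of $\Lambda$ is generic in its space $I_\tau$ over $p$ and the other members, and $I$ is algebraic over these. So the members of $\Lambda$ are independent and generic in the spaces $I_\tau$ over $k(p,I)$.

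Let $z$ be a tuple in $k'(t)$ with $\trdeg(z/k(p,I))<b$. We claim that the members of $F$ remain independent and generic over $k(p,I,z)$. Otherwise, one of them is not generic over this field and the others. By symmetry, none of the $b$ members of $\Lambda\setminus F$ of the same type is generic over $k(p,I,z,F)$. Adjoining $z$ would then lower the transcendence degree of $\Lambda$ by at least $b$, which is impossible.

It remains to construct $U$. Since $I$ is algebraic over $k(p,F)$, we have
$$\trdeg k(p,I)=\trdeg k(p,F)-\sum_\tau c_\tau\dim I_\tau\leq2N+\sum_\tau c_\tau a_\tau=O(N).$$
Let $g\in\GL_{N+1}(k)$. Because of the initial translation, $p$ and the chosen elements are jointly conjugate over $k$ to their images under $g$. As $k(gp,gF)=k(p,F)$, it follows that $I$ is conjugate to $gI$. Hence the locus of $I$ is invariant, and the orbit of $K_\tau(t)$ has dimension $O(N)$.

Let $\phi\in K_\tau(t)$, and let $U_\phi$ be the smallest subspace with $\phi\in\Sym^eU_\phi$. The space $\partial\phi$ of first derivatives of $\phi$ has dimension $\dim U_\phi$, and ${\rm End}(W)\cdot\phi=W\cdot\partial\phi$. Counting leading monomials shows that this product has dimension at least $(N+1)\dim U_\phi/e$. Modulo $K_\tau(t)$, it is a quotient of the tangent space to the orbit. So $\dim U_\phi$ is bounded. Since $\dim K_\tau(t)\leq2/\eta$, the spaces $U_\phi$ and $S$ span a subbundle $U$ of rank at most a constant $u_0=u_0(d,\eta)$. The tuple $z=\kappa'(t)$ then has bounded transcendence degree over $k(p,I)$, so the claim applies to it.

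Finally, there are boundedly many possible dimensions for a configuration of rank at most $u_0$. Each violates admissibility for at most $2\delta N+1$ values of $j$. For small $\delta$, we can therefore choose $j$ so that the $c_\tau$ are admissible.
\end{proof}

Given $\kappa'$, we can translate all the data once more by an element generic over $k'(t,F)$. This preserves degrees and the genericity of $F$. We may therefore assume that the loci of $(f(t),F)$ and of $\kappa'(t)$ are $\GL(W)$-invariant.

\begin{proposition}\label{prop-q}
There is an $\epsilon>0$, depending only on $d$, with the following property. In the situation of Proposition \ref{prop-linear}, suppose that $F$ satisfies $c\geq\gamma_dn$, and that $x>0$ and $y\leq(1+\epsilon)x$ on $C$. If $N$ is large, then $y>0$ and $U$ satisfies (\ref{eq-q}).
\end{proposition}
\begin{proof}
Put $\lambda_0=2d/(2d+3)$. Choose a rational $\epsilon>0$ with $\lambda=\lambda_0+12\epsilon<\min(1,d/3)$. We have $n>0$, since $Y_F$ is nonempty. The hypothesis gives $(d-1)N\geq(2d+1+2\sqrt{2d})n\geq(2d+5)n$. Therefore $N'=N-(N+2n)/d$ satisfies
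\begin{equation}\label{eq-N}
2n\leq\lambda_0N',\qquad N\leq3N'.
\end{equation}

Fix $r\in\{1,2\}$ and put $E_i=E_{e_i,\min(r,r_i)}$. For $\mu\geq0$, let $U^\mu\subset U$ and $K_i^\mu\subset K_i$ be the preimages of $(U/E_{1,r})^{>\mu}$ and $(K_i/E_i)^{>\mu}$. Contraction with any element of $\Sym^{e_i-1}W^*$ maps $K_i/E_i$ to $U/E_{1,r}$, so it maps $K_i^\mu$ to $U^\mu$. Hence $K_i^\mu\subset\Sym^{e_i}U^\mu$. By (\ref{eq-sparse}),
\begin{equation}\label{eq-ranks}
\sum_i\rk(K_i^\mu/E_i)\leq N\rk(U^\mu/E_{1,r})+rn.
\end{equation}

Next, we claim that
\begin{equation}\label{eq-master}
(1+\epsilon)N\deg(U^0)^*\geq\sum_i\frac1{e_i}\deg(K_i^0)^*.
\end{equation}
Let $\kappa'=(U^0,K^0_\tau)$, and let $\cK$ be the locus of $\kappa'(t)$. It is dominant, because $F$ is generic. Corollary \ref{cor-big}(1) gives a nonzero section $\psi$ on $\cI_\cK$ of a multiple $\cL$ of the class in question. We may take $\psi$ to be defined over $k$, so that it is nonzero on the fiber over $\kappa'(t)$.

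Pull $\cI_\cK$ back to $C$. Let $\nu$ be the order of vanishing of $\psi$ along the subbundle of systems annihilating $\kappa$. Over $t$, the leading term of $\psi$ is a nonzero polynomial on this subbundle, defined over $k(\kappa(t),\kappa'(t))$. By Proposition \ref{prop-linear}, it does not vanish at $F$. Evaluating along the constant section $F$ gives a nonzero section of
$$\Sym^\nu\Big(\bigoplus_iK_i/K_i^0\Big)\otimes\cL$$
on $C$. The bundles $K_i/K_i^0$ are nonpositive, so $\deg\cL\geq0$. This is (\ref{eq-master}).

Put $b_i=\deg_+(K_i/E_i)$. For $\mu\geq q_r$, we have $U^\mu=E_{1,r}$. If $r=1$, this forces $K_i^\mu=E_i$, and integrating (\ref{eq-ranks}) gives $\sum b_i\leq(N+n)q_1$. There are at least $c$ equations, so (\ref{eq-master}) yields
$$(1+\epsilon)N(x-q_1)\geq cx-\frac{N+n}d\,q_1.$$
Thus $N'q_1\leq(n+\epsilon N)x$, and $2q_1\leq\lambda x$ by (\ref{eq-N}).

Now let $r=2$, and put $y^-=\max(0,-y)$. The bundle $\Sym^{e_i}S/E_i\cong(S/L)^{r_i}\otimes\Sym^{e_i-r_i}S$ has slopes at most $2y^-$. So $K_i^\mu=E_i$ for $\mu\geq q_2+2y^-$. Integrating (\ref{eq-ranks}) gives $\sum b_i\leq(N+2n)q_2+4ny^-$. With $w=\sum_{r_i=2}1/e_i\leq N/d$, inequality (\ref{eq-master}) yields
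$$(1+\epsilon)N(x+y-q_2)\geq2cx+w(y-x)-\frac1d\sum_ib_i.$$
Since $x+y\leq3x$, we obtain
$$N'q_2\leq(2n+3\epsilon N)x+(N-w)(y-x)+\frac{4n}d\,y^-.$$
We have $N'\leq N-w\leq N$ and $y-x\leq\epsilon x$. So (\ref{eq-N}) gives
$$q_2\leq\min(x,y)+y^--(1-\lambda)x.$$
As $q_2\geq0$, this forces $y>0$, and then $q_2\leq\lambda\min(x,y)$.
\end{proof}

\begin{theorem}\label{thm-nef}
For every $\epsilon>0$, there is an $s>1$ such that the following holds for $N$ large. If a generic system has at most $2N$ equations and satisfies $c-\gamma_dn\geq\epsilon N$, then $y-sx$ is nef on its zero locus in $P$.
\end{theorem}
\begin{proof}
Choose $s$ close to $1$, and suppose that some curve $f:C\to P$ in the zero locus has $y<sx$. Since $x$ and $x+y$ are nef on $P$, we have $x>0$. Put $\eta=\epsilon/(108d)$. Discard all types with fewer than $3\eta N$ equations, and apply Proposition \ref{prop-linear}. There are at most $2d$ types, so $c$ drops by at most $6d\eta N$. As $\gamma_d\leq8$, the new system $F$ satisfies $c-\gamma_dn\geq\epsilon N/2$. It defines a smooth complete intersection in $\PP^N$. By Proposition \ref{prop-q} and Theorem \ref{thm-conormal}, the bundle $\cN$ on $C$ is nonpositive.

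Let $Z\subset P\times\VV$ be the locus of $(p,F)$, where $p=f(t)$. It is invariant, so $p$ is generic in $P$ and the fiber $Z_p$ is smooth at $F$. This fiber lies in the vector space $\VV_p$ of systems vanishing at $p$, whose dual is $\bigoplus_i\Sym^{e_i}W/E_{e_i,r_i}$. Let $\phi\in\VV_p^*$ be conormal to $Z_p$ at $F$. By Proposition \ref{prop-linear}, $Z_p$ contains every system annihilating $\kappa(t)$. Hence $\phi_i\in K_i/E_{e_i,r_i}\subset B_{e_i,r_i}$ at $t$. Moreover, $Z_p$ is invariant under the stabilizer of $p$. Hence $\langle\Theta(\phi),\xi\rangle=0$ whenever $\xi(S)=0$. In other words, $\phi\in\cN_t$.

By Corollary \ref{cor-big}(2), a positive multiple $\cL$ of $y-sx$ has a nonzero section $\psi$ on the universal zero locus, defined over $k$. Its restriction to $\VV_p$ is a nonzero polynomial. Let $\nu$ be its multiplicity at $F$. Since $(p,F)$ is generic in $Z$, the multiplicity is at least $\nu$ along all of $Z_p$. So the leading Taylor term at $F$ lies in the $\nu$th symmetric power of the conormal space. Expanding $\psi$ around the constant section $F$ along $C$, we obtain a nonzero section of $\Sym^\nu\cN\otimes\cL$. Thus $\deg\cL\geq0$, contradicting $y<sx$.
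\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm-main}
Let $d\geq2$ and $\gamma_d=(\sqrt d+\sqrt2)^2/(d-1)$. Let $X\subset\PP^N$ be a smooth complete intersection of dimension $n$ and degrees $d_1,\dots,d_c$.
\begin{enumerate}
\item For every $\epsilon>0$, there is an $N_0(d,\epsilon)$ such that $\Omega_X$ is ample whenever $X$ is general, $N\geq N_0(d,\epsilon)$, all $d_i\geq d$ and
$$c\geq(\gamma_d+\epsilon)n.$$
\item If all $d_i=d$ and $\Omega_X$ is ample, then
$$c\geq\gamma_d(n-2\sqrt n).$$
\end{enumerate}
\end{theorem}
\begin{proof}
For (1), we degenerate to products, following Xie \cite{Xie}. Write each $d_i$ as a sum of integers between $d$ and $2d-1$. Let $G_i$ be a product of forms of these degrees, all chosen independent and generic. If $G_i$ vanishes on $E_{d_i,2}$ at a point of $P$, then either one factor vanishes on $E_{e,2}$, where $e$ is its degree, or two factors vanish at the point $L$. So the locus $Y\subset P$ defined by the $G_i$ and their differentials is a finite union of sets $Y_F$, with $F$ generic and $\sum r_i=2c$. The hypothesis gives
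$$c-\gamma_dn\geq\frac{\epsilon N}{1+\gamma_d+\epsilon}.$$
By Theorem \ref{thm-nef}, $y-sx$ is nef on $Y$ for some $s>1$. The class $2x+y$ is ample on $P$, and
$$(s+2)(y-x)=3(y-sx)+(s-1)(2x+y).$$
Hence $y-x$ is ample on $Y$. Ampleness is an open condition in proper families \cite[Theorem 1.2.17]{Lazarsfeld}, so $y-x$ is ample on $\PP\Omega_X$ for general $X$.

For (2), we may assume $n\geq5$. The total Segre class of $\Omega_X$ is
$$\sum_js_jH^j=\frac{(1+dH)^c}{(1+H)^{N+1}},$$
and ampleness gives $s_j>0$ for $0\leq j\leq n$. Taking the logarithmic derivative yields
$$(j+1)s_{j+1}+(d+1)js_j+d(n+j)s_{j-1}=(cd-N-1)s_j.$$
Let $m=\lceil\sqrt n\rceil$. Divide by $s_j$ and sum over $n-m\leq j\leq n-1$. For $n-m<j<n$, we have
$$j\frac{s_j}{s_{j-1}}+d(n+j)\frac{s_{j-1}}{s_j}\geq2\sqrt{dj(n+j)}\geq2\sqrt{2d}\,(n-m).$$
It follows that
$$cd-N-1\geq(d+1+2\sqrt{2d})(n-m)\Big(1-\frac1m\Big)\geq(d+1+2\sqrt{2d})(n-2\sqrt n).$$
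Since $N=n+c$, we conclude that $c(d-1)\geq(d+2+2\sqrt{2d})(n-2\sqrt n)$.
\end{proof}

Since $\gamma_2=8$ and $\gamma_{15}<2<\gamma_{14}$, we obtain the following.

\begin{corollary}
\begin{enumerate}
\item The least $c$ for which a general $n$-dimensional complete intersection of $c$ quadrics has ample cotangent bundle is finite for every $n$, and equals $(8+o(1))n$.
\item For all but finitely many pairs $(n,c)$ with $c\geq2n-2$, a general complete intersection with all $d_i\geq15$ has ample cotangent bundle. This fails if $15$ is replaced by $14$.
\end{enumerate}
\end{corollary}

\begin{remark}
We have determined the threshold only to first order, and the compactness argument in Lemma \ref{lem-scaling} leaves $N_0$ inexplicit. We also do not obtain a sharp version of the statement in \cite{CR} on the twists $\Omega_X(-a)$. It is natural to ask whether, for equal degrees, positivity of $s_1,\dots,s_n$ is exactly the condition for the general $X$ to have ample cotangent bundle.
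\end{remark}

\end{document}
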